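\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde O}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\diam}{\operatorname{diam}}
\title{Near-Linear Time Matching Cost Estimation in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider estimating the cost of a minimum-weight perfect matching of $n$ points in $\R^d$. For large $d$, known algorithms trade accuracy for speed: in Euclidean space, an $O(c)$ approximation takes time $dn^{1+O(1/c^2)}$.

We show that this trade-off is unnecessary. The cost can be estimated within an \emph{absolute constant} factor in $\tO(nd)$ time under $\ell_2$ and $\ell_1$, and in $\tO(nd^3)$ time under every $\ell_p$ norm, including $\ell_\infty$. These bounds follow from one theorem about general metrics: a spanner with $m$ edges and stretch $c$, together with a distance oracle, yields a constant-factor estimate in $\tO(c^4m)$ time. Thus the stretch affects only the running time, and we prove that it must do so polynomially.
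\end{abstract}

\section{Introduction}

Minimum-weight perfect matching is one of the basic problems of geometric optimization. Given an even number $n$ of points with distance function $D$, it asks for
\[
\OPT=\min_{N}\sum_{uv\in N}D(u,v),
\]
where $N$ ranges over all partitions of the points into pairs. The problem is solvable in polynomial time \cite{Edm65}, and it has fast approximation schemes in fixed dimension \cite{Vai89,Aro98,VA99}.

In high dimensions the picture is less satisfactory. The known subquadratic algorithms rely on approximate near neighbor search \cite{GIV01}. For instance, locality-sensitive hashing \cite{IM98,AI06} gives Euclidean spanners with stretch $O(c)$ and about $n^{1+1/c^2}$ edges \cite{HIS13}, on which one can run the algorithm of Goemans and Williamson \cite{GW95}. Every constant ratio obtained this way costs a polynomial factor over linear time. In near-linear time the ratio is roughly $\sqrt{\log n}$ for $\ell_2$ and $\log n$ for $\ell_1$.

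For some problems, estimating the optimal cost is much easier than finding a solution. The costs of the minimum spanning tree \cite{CS09} and of uniform facility location \cite{BCIS05} can be estimated within a constant factor from $\tO(n)$ distance queries in any metric. No such general result is possible for matching, where every approximation factor requires $\Omega(n^2)$ queries \cite{BCIS05}. This leaves the question of whether the cost of a high-dimensional \emph{geometric} matching has a constant-factor estimate in near-linear time.

\paragraph{Our results}
We answer this question affirmatively. The only geometric input that we need is a sparse spanner, which may be quite inaccurate.

\begin{theorem}\label{t:main}
There is an absolute constant $\alpha_0$ for which the following holds. Given oracle access to an $n$-point metric with distances in $[1,\Phi]$, and a $c$-spanner of it with $m$ edges, one can compute a number in $[\OPT,\alpha_0\OPT]$, with probability at least $1-1/n$, in $c^4m\log^{O(1)}(n\Phi)$ time and queries.
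\end{theorem}

This has the following consequences, summarized in Table \ref{tab:main}.
\begin{enumerate}
\item A constant-factor estimate for $n$ points in $\R^d$, in $\tO(nd)$ time under $\ell_1$ and $\ell_2$, and in $\tO(nd^3)$ time under any $\ell_p$ (Corollary \ref{c:norms}). There is no dependence on the spread of the points. The first bound is the input size up to logarithmic factors. To our knowledge, no constant-factor estimate in $dn^{1+o(1)}$ time was known.
\item A constant-factor estimate in $\tO(\Phi^4n)$ time for an \emph{arbitrary} metric with distances in $[1,\Phi]$, since any spanning star is a $2\Phi$-spanner. We also show that $\Omega(n\min(\Phi,n))$ queries are needed for large $\Phi$ (Theorem \ref{t:lower}). So the dependence on $c$ in Theorem \ref{t:main} must be polynomial.
\end{enumerate}
Our constant is large and unoptimized: the proof gives $\alpha_0<3\cdot10^7$. The algorithm returns the cost and not a matching. In the setting of Theorem \ref{t:main}, neither a matching nor a ratio arbitrarily close to $1$ is attainable (Section \ref{s:lower}).

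\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
Metric & Spanner stretch used & Ratio & Time\\
\hline
$\ell_2^d$, previous & $O(c)$ & $O(c)$ & $\tO(dn^{1+O(1/c^2)})$\\
$\ell_1^d$, previous & $O(c)$ & $O(c)$ & $\tO(dn^{1+O(1/c)})$\\
\hline
$\ell_1^d$ and $\ell_2^d$ & $O(\log nd)$ & $O(1)$ & $\tO(nd)$\\
$\ell_p^d$, $1\le p\le\infty$ & $\tO(\sqrt d)$ & $O(1)$ & $\tO(nd^3)$\\
Distances in $[1,\Phi]$ & $2\Phi$ & $O(1)$ & $\tO(\Phi^4n)$\\
\hline
\end{tabular}
\caption{Estimating the matching cost. The last three rows follow from Theorem \ref{t:main}.}\label{tab:main}
\end{table}

\paragraph{Related work}
Closest in spirit is the near-linear time constant-factor estimate of Indyk \cite{Ind07} for \emph{bipartite} matching in the plane. It uses a crude approximation to importance-sample local subproblems, and we borrow this idea. Its subproblems come from shifted grids, whose loss grows with the dimension. For bipartite matching in high dimensions, recent work gives $(1+\epsilon)$-approximations in mildly subquadratic time \cite{BCJW25}. New spanner constructions \cite{APSZ26} still trade stretch against the exponent. For metric Steiner forest with $k$ demands, an $O(\log k)$-approximate cost is computable in $\tO(k)$ time \cite{MT26}.

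We use several other known ideas. Estimating a cost by sampling small components is due to Chazelle, Rubinfeld and Trevisan \cite{CRT05}, and to Czumaj and Sohler \cite{CS09} for metrics. Bounding neighborhoods by the distance to random landmarks follows Thorup and Zwick \cite{TZ05}. Our moat growing process is a variant of \cite{GW95}. As in distributed implementations \cite{LP14,CML24}, it updates activity only at geometrically increasing times.

\paragraph{Our Techniques: Local Cost}
We sample about $\sqrt n$ landmarks and first study a relaxation in which any point may be sent to a landmark. Only $\tO(\sqrt n)$ points are closer to a given point than its nearest landmark, so we can read all distances among them in $\tO(n)$ time. The difficulty is that moat growing is not local. Parity is a global property of a cluster, and a moat crosses inactive clusters instantly. We therefore impose a speed limit on moats, and we treat clusters of large diameter as odd. Both rules tighten geometrically with the scale. The losses and the dependency radii then form geometric series, so we lose a constant factor in total instead of one per scale.

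\paragraph{Our Techniques: Global Cost}
It remains to match the landmarks that the relaxation leaves with the wrong parity. We never learn which ones these are. Instead we repair the spanner, using a sample of points at each scale. Where the sample is sparse, we add exact edges. Where it is crowded we cannot afford to, so we divide the spanner's lengths by $c$. This may underestimate the local cost badly, but that part is estimated separately. It does little harm to routes between landmarks, because crowded regions contain a very cheap network that all these routes can share.

\section{Preliminaries}

Let $(X,D)$ be a metric with $n=|X|$ even and distances between distinct points in $[1,\Phi]$. We write $D(F)$ for the total length of an edge set $F$, and $B(u,r)$ for a closed ball. We work in the real RAM with floors and logarithms. The notation $\tO$ hides factors polylogarithmic in $n\Phi$, or in $nd$ for points in $\R^d$.

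\begin{definition}[Spanner]
A graph $H$ on $X$, with edge lengths given by $D$, is a \emph{$c$-spanner} if its shortest path metric satisfies $D_H\le cD$.
\end{definition}

\begin{definition}[Join]
For a set $U$ of even size, a \emph{$U$-join} is an edge set whose odd-degree vertices are exactly $U$. We write $\opt_G(U)$ for the minimum weight of a $U$-join in a weighted graph $G$, and $\opt(U)$ when $G$ is the complete graph with weights $D$.
\end{definition}

A $U$-join contains edge-disjoint paths that pair up $U$. Hence $\opt(U)$ is the minimum cost of a perfect matching of $U$, and $\OPT=\opt(X)$. Adding joins modulo $2$ gives $\opt_G(U\triangle U')\le\opt_G(U)+\opt_G(U')$.

\begin{fact}[\cite{GW95,CHLP01}]\label{f:gw}
In a connected graph $G$ with $m$ edges and nonnegative weights, a $U$-join of weight at most $3\opt_G(U)$ can be found in $O(m\log^2m)$ time.
\end{fact}

We may assume $n\ge100$ and $c\le n$, as otherwise we can apply Fact \ref{f:gw} to the complete graph. We begin by applying it to $H$ and shortcutting the resulting paths. This gives a perfect matching $M$, the \emph{guide}, whose cost $W=D(M)$ satisfies
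\[
\OPT\le W\le3c\,\OPT.
\]
Let $u'$ be the partner of $u$ in $M$, and let $\mu(u)=D(u,u')$.

\begin{definition}[Landmark Cost]
Let $S$ be the set formed by $\lceil\sqrt n\rceil$ independent uniform samples from $X$, called \emph{landmarks}, and let $\rho(v)=D(v,S)$. The \emph{landmark cost} is
\[
A=\min\{\opt(X\setminus U):U\subseteq S,\ |U|\text{ even}\}.
\]
\end{definition}

Any fixed set of $\lceil2\sqrt n\ln n\rceil$ points misses $S$ with probability at most $n^{-2}$. So with probability at least $1-1/n$,
\begin{equation}\label{e:balls}
|\{v:D(u,v)<\rho(u)\}|=O(\sqrt n\log n)\qquad\text{for all }u\in X.
\end{equation}

\section{Near-Linear Time Estimator for the Landmark Cost}

This section proves the following theorem.

\begin{theorem}\label{t:local}
Fix $S$ satisfying \eqref{e:balls}. There is a number $\Psi$ with $A/56000\le\Psi\le12\,\OPT$ that can be estimated within $\pm\epsilon\,\OPT$, with probability $0.99$, in $\tO(cn/\epsilon^2)$ time.
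\end{theorem}

\subsection{Local Moat Growing}

Fix $Y\subseteq X$ and a penalty $\lambda>0$. Let $\Pi$ be the minimum, over all matchings $N$ in $Y$, of $D(N)$ plus $\lambda$ times the number of unmatched points. Let $L\ge1$ be the least integer with $4^{1-L}\lambda\le1$. Put $\eta=1/200$, and for $1\le j\le L$ put
\[
t_j=4^{j-L}\lambda,\qquad \eta_j=2^{j-L}\eta,\qquad R_j=t_j/\eta_j=2^{j-L}\lambda/\eta.
\]
Thus $t_1\le\min(1,\lambda)$ and $\sum_j\eta_j\le2\eta$.

The process maintains radii $y_j:Y\to\R_{\ge0}$, starting from $y_1=0$. A pair $uv$ is \emph{tight} at time $j$ if $D(u,v)\le y_j(u)+y_j(v)$. The \emph{$j$-clusters} are the connected components of the graph of tight pairs. The \emph{slack} $s_j(u,v)$ is $0$ if $u,v$ are in the same $j$-cluster, and $D(u,v)-y_j(u)-y_j(v)$ otherwise.

\begin{center}
\fbox{\begin{minipage}{0.92\linewidth}
\textbf{Algorithm 1: Local Moat Growing.} For $j=1,\dots,L$:
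\begin{enumerate}
\item Call a $j$-cluster \emph{wide} if its diameter exceeds $R_j$, and \emph{narrow} otherwise. Call it \emph{active} if it is wide or has odd size.
\item Let $\delta_j(v)$ be the shortest path distance from $v$ to the union of the active clusters, in the complete graph on $Y$ with lengths $s_j+\eta_jD$. It is $\infty$ if no cluster is active.
\item Set $f_j(v)=\max(0,t_j-\delta_j(v))$ and $y_{j+1}=y_j+f_j$.
\end{enumerate}
\end{minipage}}
\end{center}

The $1$-clusters are singletons, and clusters only merge. Let $a_i(C)$ be the number of active $i$-clusters contained in $C$, and define
\[
g_j(C)=\sum_{i<j}t_i\,a_i(C),\qquad\Gamma=g_{L+1}(Y).
\]
For each $j$, the values $g_j(C)$ over all $j$-clusters $C$ sum to at most $\Gamma$.

\begin{lemma}[Growth Pays for Clusters]\label{l:pay}
Every $j$-cluster $C$, $1\le j\le L+1$, has $\diam C\le6g_j(C)$. It also has a matching of cost at most $6g_j(C)$ that misses at most one of its points.
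\end{lemma}
\begin{proof}
Let $U$ be an even set that is either a pair of points of $C$, or $C$ with at most one point removed. We show that $\opt(U)\le6g_j(C)$. Let
\[
\sigma_i(u,v)=\max(0,D(u,v)-y_i(u)-y_i(v)),
\]
and let $m_i$ be the minimum $\sigma_i$-weight of a $U$-join inside $C$. Then $m_1=\opt(U)$. Also $m_j=0$, since tight pairs connect $C$. It suffices to prove $m_i\le m_{i+1}+6t_ia_i(C)$ for $i<j$.

Let $\Delta$ be the shortest path pseudometric of $\sigma_i$ on $C$. It vanishes within $i$-clusters, so $\Delta\le s_i$. Suppose $v\in C$ has $f_i(v)>0$, and take a shortest path realizing $\delta_i(v)$. Consecutive vertices $x,x'$ on it satisfy $s_i(x,x')\le|f_i(x)-f_i(x')|$, so they lie in one $(i+1)$-cluster. The path therefore stays in $C$, and $v$ is within $\Delta$-distance $t_i-f_i(v)$ of an active $i$-cluster in $C$. In particular, if $a_i(C)=0$ then $f_i$ vanishes on $C$ and $m_i=m_{i+1}$.

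Assume $a_i(C)\ge1$. Form $Q$ by choosing one point from each $i$-cluster in $C$ that is active or contains an odd number of points of $U$. At most two of these clusters are inactive, so $|Q|\le3a_i(C)$. Let $U'\subseteq Q$ represent the clusters that contain an odd number of points of $U$. The set $U\triangle U'$ has a join made of pairs tight at time $i$. Hence replacing $U$ by $U'$ changes neither $m_i$ nor $m_{i+1}$.

Mark $v\in C$ if $v\in Q$ or $f_i(v)>0$. Each marked $v$ has some $q(v)\in Q$ with $\Delta(v,q(v))\le t_i-f_i(v)$, and we take $q(v)=v$ on $Q$. Take paths pairing up $U'$ with total $\sigma_{i+1}$-weight $m_{i+1}$, and cut them at all marked points. On the interior of a resulting segment $P$ from $u$ to $v$ we have $f_i=0$. Thus $\sigma_i(P)\le\sigma_{i+1}(P)+f_i(u)+f_i(v)$, and
\[
\Delta(q(u),q(v))\le\sigma_{i+1}(P)+2t_i.
\]
The pairs $q(u)q(v)$ form a multigraph on $Q$ with odd-degree set $U'$. Deleting loops and cycles leaves a $U'$-join with fewer than $|Q|$ edges. Therefore $m_i\le m_{i+1}+2t_i|Q|$.
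\end{proof}

\begin{lemma}[Odd Clusters Must Be Exited]\label{l:exit}
Let $C$ be an odd $(j+1)$-cluster, $1\le j\le L$. Let $N$ be a matching in $Y$ that covers $C$, and let $N[C]$ be its edges inside $C$. Then some $uv\in N$ with $u\in C$ and $v\notin C$ satisfies
\[
t_j\le f_j(u)+\sum_{e\in N[C]}\bigl(s_j(e)+\eta_jD(e)\bigr)+6\eta_jg_{j+1}(C).
\]
\end{lemma}
\begin{proof}
Contract each $j$-cluster in $C$ to a node, and $Y\setminus C$ to one more node $z$. In the resulting multigraph of $N$, the node $z$ has odd degree. Its component therefore contains another node of odd degree, which is an odd, hence active, $j$-cluster. Take a simple path from that cluster to $z$, and let $uv$ be its last edge. Crossing a $j$-cluster $C'$ on the way to $u$ costs at most $\eta_j\diam C'$ under the lengths $s_j+\eta_jD$. By Lemma \ref{l:pay} these diameters sum to at most $6g_{j+1}(C)$. This bounds $\delta_j(u)$ by the last two terms of the claim, and $t_j\le f_j(u)+\delta_j(u)$.
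\end{proof}

\begin{lemma}[Growth Approximates Cost]\label{l:approx}
$\Pi/7\le\Gamma\le11\,\Pi$.
\end{lemma}
\begin{proof}
Let $o_j$ be the number of odd $j$-clusters, so that $o_{L+1}\le o_L\le a_L(Y)$. Lemma \ref{l:pay} gives $\Pi\le6\Gamma+\lambda o_{L+1}\le7\Gamma$.

For the other direction, let $N$ attain $\Pi$, with $k$ unmatched points. Sum Lemma \ref{l:exit} over the odd $(j+1)$-clusters covered by $N$, which are all but at most $k$ of them. In step $j$, an edge inside a $(j+1)$-cluster loses all its slack, and an edge $uv$ between two such clusters loses $f_j(u)+f_j(v)$. Hence
\[
t_jo_{j+1}\le s_j(N)-s_{j+1}(N)+\eta_j\bigl(D(N)+6\Gamma\bigr)+t_jk.
\]
Since $s_1=D$ and $\sum_jt_j\le\frac43\lambda$, summing gives $\sum_jt_jo_{j+1}\le\frac43\Pi+12\eta\Gamma$. Every point contributes at least $t_1/2$ to $\Pi$, so $t_1o_1\le2\Pi$. Using $t_{j+1}=4t_j$, we get
\[
\sum_{j\le L}t_jo_j\le\tfrac{22}3\Pi+48\eta\Gamma.
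\]
By Lemma \ref{l:pay} there are at most $6\Gamma/R_j$ wide $j$-clusters. They contribute at most $\sum_j6\eta_j\Gamma\le12\eta\Gamma$ to $\Gamma$. Altogether $\Gamma\le\frac{22}3\Pi+0.3\,\Gamma$.
\end{proof}

\begin{lemma}[Locality]\label{l:local}
Let $u\in Y$ and $Y'=Y\cap B(u,6\lambda/\eta)$. Run Algorithm 1 with penalty $\lambda$ on both $Y$ and $Y'$. For every $j\le L$, if the $j$-cluster of $u$ is narrow in one run, then it is the same set in the other.
\end{lemma}
\begin{proof}
Say that the runs \emph{agree} on a ball at time $j$ if its points in $Y$ all lie in $Y'$ and have the same radii $y_j$ in both runs. Pairs tight at time $j$ have length at most $2\sum_{i<j}t_i\le R_j$.

First suppose the runs agree on $B(v,2R_j)$ at time $j$, and the $j$-cluster $C$ of $v$ is narrow in one run. Every pair that meets $C$ and is tight in either run lies in this ball, and so is tight in both. Thus $C$ is a cluster in both runs. In particular, $v$ has the same activity in both.

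Next suppose they agree on $B(v,3R_j)$ at time $j$, and $\delta_j(v)<t_j$ in one run. Take a shortest path from $v$, ending at its first active vertex. Its $D$-length is below $t_j/\eta_j=R_j$. By the previous paragraph, its vertices have the same activity in both runs, and the inactive ones have the same clusters. Every edge of the path has an inactive endpoint, so it has the same slack in both runs. By symmetry, $f_j(v)$ is the same in both.

By induction, the runs agree at time $j$ on the ball around $u$ of radius $6R_L-3\sum_{i<j}R_i$. This radius is at least $2R_j$, which proves the lemma.
\end{proof}

\subsection{Our Estimator}

We now choose penalties proportional to $\rho$. Let $\kappa=\eta/10$. For $\theta\in[0,1)$, put $v\in X\setminus S$ in \emph{level} $\lfloor\theta+\log_2\rho(v)\rfloor$. Run Algorithm 1 separately on each level $k$, with penalty $\lambda=\kappa2^{k-\theta}$. Every point $v$ of that level has
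\begin{equation}\label{e:penalty}
\kappa\rho(v)/2<\lambda\le\kappa\rho(v).
\end{equation}
Let $\Pi(\theta)$ and $\Gamma(\theta)$ be the sums of $\Pi$ and $\Gamma$ over the levels.

For $u\notin S$, say that $\theta$ \emph{separates} $u$ from $v$ if $v$ is not in the level of $u$. For uniform $\theta$,
\begin{equation}\label{e:sep}
\rho(u)\cdot\Pr[\theta\text{ separates }u\text{ from }v]\le3D(u,v).
\end{equation}
Indeed, $|\rho(u)-\rho(v)|\le D(u,v)$. If $\rho(v)\le\rho(u)/2$, this gives $\rho(u)\le2D(u,v)$. Otherwise the probability is at most $|\log_2(\rho(u)/\rho(v))|\le2D(u,v)/(\rho(u)\ln2)$.

Restrict an optimal perfect matching to the levels. By \eqref{e:penalty} and \eqref{e:sep}, $\E\,\Pi(\theta)\le(1+6\kappa)\OPT$. Conversely, take the matchings attaining $\Pi(\theta)$ and join each unmatched point to its nearest landmark. This is an $(X\setminus U)$-join for some even $U\subseteq S$, so $A\le2\Pi(\theta)/\kappa$. Lemma \ref{l:approx} now gives
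\begin{equation}\label{e:gamma}
A/28000\le\E\,\Gamma(\theta)\le12\,\OPT.
\end{equation}

We will sample clusters through their guide weight. Let $\mu_\theta(u)=\mu(u)+\rho(u)$ if $\theta$ separates $u$ from $u'$, and $\mu_\theta(u)=\mu(u)$ otherwise. Extend $\mu$ and $\mu_\theta$ additively to sets. Call a $j$-cluster $C$, with $j\le L$, \emph{counted} if it is odd and narrow and $\mu_\theta(C)\ge t_j/16$. Let $\Psi(\theta)$ be the sum of $t_j$ over all levels, all $j$, and all counted $j$-clusters. Define $\Psi=\E\,\Psi(\theta)$.

\begin{lemma}\label{l:counted}
$\Gamma(\theta)/2\le\Psi(\theta)\le\Gamma(\theta)$.
\end{lemma}
\begin{proof}
Counted clusters are active, which gives the upper bound. For the lower bound, fix a level. We claim that every active $j$-cluster $C$ that is not counted has $g_j(C)\ge R_j/16$. Given the claim, such clusters contribute at most $\sum_jt_j\cdot16\Gamma/R_j\le32\eta\Gamma\le\Gamma/2$.

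If $C$ is wide, the claim follows from Lemma \ref{l:pay}. Otherwise $C$ is odd and $\mu_\theta(C)<t_j/16$. Then $j\ge2$, because $\mu\ge1\ge t_1$. Since $\rho\ge\lambda\ge t_j$ on the level, no point of $C$ is separated from its partner. So we may apply Lemma \ref{l:exit}, at step $j-1$, to the guide edges that meet $C$. The exit edge $uu'$ is not tight at time $j$, so $f_{j-1}(u)\le\mu(u)$. Each guide edge $xx'$ inside $C$ contributes at most $2D(x,x')=\mu(x)+\mu(x')$. Hence
\[
t_{j-1}\le\mu(C)+6\eta_{j-1}g_j(C)\le t_{j-1}/4+6\eta_{j-1}g_j(C),
\]
and $g_j(C)\ge R_{j-1}/8=R_j/16$.
\end{proof}

\subsection{Evaluating the Estimator}

\begin{proof}[Proof of Theorem \ref{t:local}]
The bounds on $\Psi$ follow from \eqref{e:gamma} and Lemma \ref{l:counted}. We construct an unbiased estimate $\xi$ of $\Psi$.

Draw $u\in X$ with probability $\mu(u)/(2W)$. If $u\in S$, set $\xi=0$. Otherwise let $z(u)=\int_0^1\mu_\theta(u)\,d\theta$, which is at most $4\mu(u)$ by \eqref{e:sep}. Draw $\theta$ with density $\mu_\theta(u)/z(u)$. This density has at most three constant pieces, determined by $\mu(u)$, $\rho(u)$ and $\rho(u')$. With $C_j$ denoting the $j$-cluster of $u$, set
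\[
\xi=\frac{2Wz(u)}{\mu(u)}\sum_{j:\,C_j\text{ counted}}\frac{t_j}{\mu_\theta(C_j)}.
\]
Then
\[
\E\,\xi=\int_0^1\sum_{u\notin S}\ \sum_{j:\,C_j\text{ counted}}\frac{t_j\,\mu_\theta(u)}{\mu_\theta(C_j)}\,d\theta=\Psi.
\]
Also $0\le\xi\le128WL$, and $L=O(\log2\Phi)$ in every level. Thus $\operatorname{Var}\xi\le\tO(c)\,\OPT\cdot\Psi=\tO(c)\,\OPT^2$. By Chebyshev's inequality, it suffices to average $\tO(c/\epsilon^2)$ independent copies.

To compute $\xi$, scan $X$ to find $B(u,6\lambda/\eta)$. Its radius is at most $0.6\rho(u)$ by \eqref{e:penalty}, so it has $\tO(\sqrt n)$ points by \eqref{e:balls}. Compute $\rho$ for these points and their guide partners, at $O(\sqrt n)$ queries each. Keep the points in the level of $u$ and run Algorithm 1 on them. Each step takes time quadratic in their number. By Lemma \ref{l:local}, this identifies the counted clusters $C_j$. The total time is $\tO(n)$.
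\end{proof}

\section{Near-Linear Time Algorithm for the Matching Cost}

We next account for the part of the cost that the landmarks hide.

\begin{theorem}\label{t:global}
Fix $S$. In $\tO(c^4m)$ time one can compute a number $Z$ such that, with probability at least $0.98$,
\[
Z\le9\,\OPT\qquad\text{and}\qquad\OPT\le20A+6Z.
\]
\end{theorem}

Together with Theorem \ref{t:local}, this gives the main result.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $a=20\cdot56000$. Obtain an estimate $\hat\Psi$ from Theorem \ref{t:local} with $\epsilon=1/(2a)$, aborting if it exceeds its time bound. With probability at least $0.96$, \eqref{e:balls} holds and both theorems succeed. In that case
\[
\OPT\le a\Psi+6Z\le a\hat\Psi+6Z+\OPT/2.
\]
So $2(a\hat\Psi+6Z)$ lies between $\OPT$ and $(24a+109)\OPT$. Return the median of $O(\log n)$ independent repetitions.
\end{proof}

\subsection{The Discounted Graph}

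Let $r_*=W/(1200c^2|S|)$. The \emph{scales} are $r_*,r_*/2,r_*/4,\dots$, ending with the first one that is at most $1$. Let $h=O(\log n\Phi)$ be their number, and put
\[
P=\ln(400n^2h),\qquad\beta=15c,\qquad\Lambda=2\beta(1+ch),\qquad K=\lceil3600\,c\Lambda Ph\rceil=\tO(c^3).
\]
Each guide edge $e$ draws an independent uniform $\omega_e\in[0,1]$. It is \emph{$r$-sampled} if it meets $S$ or if $\omega_e\le PD(e)/r$. Let $X_r$ be the set of endpoints of the $r$-sampled edges. These sets shrink as $r$ grows. For every scale, $r\,\E|X_r|\le2PW+2|S|r_*\le3PW$. By Markov's inequality, with probability at least $0.99$,
\begin{equation}\label{e:size}
\sum_rr|X_r|\le300PhW.
\end{equation}
We abort if this fails. Call a point \emph{$r$-crowded} if at least $K$ points of $X_r$ lie within $D_H$-distance $6cr$ of it. The graph $G$ has the following edges.
\begin{enumerate}
\item With weight $D$: the edges of $H$ and $M$, and all pairs in $X_{r_*}$.
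\item With weight $D$: for each scale $r$, an edge from each $x\in X_r$ to each of its $K$ nearest points of $X_r$ under $D_H$ (to all of $X_r$ if it has fewer than $K$ points).
\item With weight $D/c$: for each scale $r$, a copy of every edge of $H$ that has length at most $3cr$ and an $r$-crowded endpoint. We call this copy \emph{$r$-discounted}.
\end{enumerate}
For one scale, the $K$ nearest points of $X_r$ to all vertices can be found in $\tO(Km)$ time. To do so, run Dijkstra's algorithm from all of $X_r$ at once, letting each vertex accept at most $K$ distinct sources. By \eqref{e:size}, $|X_{r_*}|=\tO(c^2\sqrt n)$. So $G$ is built in $\tO(c^3m+c^4n)$ time. Let $D_G$ be its shortest path metric.

\begin{lemma}\label{l:edges}
Let $x,y\in X_r$. If $r=r_*$ or $D(x,y)\le3r$, then $D_G(x,y)\le D(x,y)$.
\end{lemma}
\begin{proof}
If $r=r_*$, then $xy$ is an edge of $G$. Otherwise $D_H(x,y)\le3cr$. If fewer than $K$ points of $X_r$ lie within $D_H$-distance $3cr$ of $x$, then $xy$ is again an edge. If not, every vertex on a shortest $H$-path from $x$ to $y$ is $r$-crowded. That path then has a discounted copy, of weight $D_H(x,y)/c\le D(x,y)$.
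\end{proof}

\begin{lemma}[Matchings Stay Cheap]\label{l:upper}
Fix an even set $U\subseteq S$. With probability at least $0.995$, $\opt_G(X\setminus U)\le3\opt(X\setminus U)$.
\end{lemma}
\begin{proof}
Let $N$ be an optimal perfect matching of $X\setminus U$, chosen independently of the $\omega_e$. The multigraph $M+N$ consists of alternating cycles and alternating paths with ends in $U$. Delete the $r$-sampled guide edges, and call each remaining component that contains an edge of $N$ an \emph{$r$-piece}. Guide edges meeting $U$ are always deleted. So a piece is either a cycle, or a path that begins and ends with edges of $N$ and has both ends in $X_r$. Each $r$-piece lies in a single piece at every larger scale.

A fixed subpath or cycle whose guide edges have total length above $r$ contains no $r$-sampled edge with probability at most $e^{-P}$. There are at most $2n^2$ subpaths and cycles, and $h$ scales. So with probability at least $0.995$, for all $r$, every $r$-piece has guide length at most $r$. Assume this holds.

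Let $\ell(I)$ be the total length of the edges of $N$ in a piece $I$. Call an $r$-piece \emph{long} if $\ell(I)\ge r$. At the smallest scale every piece is long. For each edge of $N$, select its piece at the largest scale at which that piece is long. Because pieces are nested, the selected pieces partition $N$.

Let $I$ be selected at scale $r$. If $I$ is a cycle, replace its edges of $N$ by its guide edges. If $I$ is a path with ends $x,y$, replace them by its guide edges plus a shortest $G$-path from $x$ to $y$. Neither replacement changes any degree modulo $2$. In the second case, $D(x,y)\le\ell(I)+r$. If $r<r_*$, then the $2r$-piece containing $I$ is not long, so $\ell(I)<2r$ and $D(x,y)\le3r$. Hence Lemma \ref{l:edges} applies. In both cases the replacement weighs at most $\ell(I)+2r\le3\ell(I)$. Summing modulo $2$ gives the required join.
\end{proof}

\begin{lemma}[Discounts Do Not Help Landmarks]\label{l:lower}
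If \eqref{e:size} holds, then every even set $U\subseteq S$ satisfies $\opt(U)\le3\opt_G(U)+\OPT/2$.
\end{lemma}
\begin{proof}
The objects in this proof are used only in the analysis.

\smallskip\noindent\textbf{A cheap network.}
For each scale $r$, choose a maximal set $Q_r$ of $r$-crowded points with pairwise $D_H$-distances above $12cr$. We call them \emph{hubs}. Their $D_H$-balls of radius $6cr$ are disjoint, so $|Q_r|\le|X_r|/K$. By maximality, we can assign to each $r$-discounted edge a hub in $Q_r$ that is within distance $15cr=\beta r$ of both its endpoints.

For a set of pairs $F$, let $D_F$ be the shortest path pseudometric of the complete graph in which pairs in $F$ have length $0$ and all others have length $D$. Start with $F=\emptyset$. While some scale $r$ has hubs $q,q'\in Q_r$ with $0<D_F(q,q')\le\Lambda r$, add the edges of a shortest $D_F$-path between them to $F$. This increases $D(F)$ by at most $\Lambda r$ and merges two zero-distance classes of $Q_r$. So the process stops, and by \eqref{e:size},
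\[
D(F)\le\sum_r\Lambda r|Q_r|\le\frac{300\Lambda PhW}{K}\le\frac W{12c}\le\frac{\OPT}4.
\]
At the end, any two hubs in $Q_r$ have $D_F$-distance either $0$ or more than $\Lambda r$.

\smallskip\noindent\textbf{Removing the discounts.}
We claim that for all $x,y\in X$,
\begin{equation}\label{e:route}
D_F(x,y)\le3D_G(x,y)+180\,c\,r_*.
\end{equation}
Consider walks with two kinds of steps: discounted edges, priced at $D/c$, and \emph{plain} steps between arbitrary points, priced at $D_F$. The price of such a walk is at least $1/c$ times the $D_F$-distance between its ends. A shortest $G$-path gives a walk from $x$ to $y$ of price at most $D_G(x,y)$. We remove its discounted edges one scale at a time.

Suppose the walk has price $p$, and fix a scale $r$. Take its first $r$-discounted edge, and then the last $r$-discounted edge whose hub is at $D_F$-distance $0$ from the hub of the first. Replace these two edges and everything between them by one plain step, whose price is at most $2\beta r$. Repeat on the rest of the walk, and let $k$ be the number of replacements.

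The hubs of two consecutive replacements are at nonzero $D_F$-distance, and hence more than $\Lambda r$ apart. So the part of the walk kept between them has price at least $(\Lambda-2\beta)r/c=2\beta hr$. It follows that $(k-1)2\beta r\le p/h$. The new price is therefore at most $(1+1/h)p+2\beta r$.

After all $h$ scales, only plain steps remain. The price is then at most $e\,(D_G(x,y)+4\beta r_*)$, which proves \eqref{e:route}.

\smallskip\noindent\textbf{Sharing the network.}
Pair up $U$ as in an optimal $U$-join of $G$, and add shortest $D_F$-paths for these pairs modulo $2$. The result is a $U$-join that uses each edge of $F$ at most once. There are at most $|S|/2$ pairs, so \eqref{e:route} gives
\[
\opt(U)\le D(F)+3\opt_G(U)+90\,c\,r_*|S|.
\]
The last term equals $3W/(40c)$, which is at most $\OPT/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Use Fact \ref{f:gw} to compute $Z$ with $\opt_G(X)\le Z\le3\opt_G(X)$. Let $U\subseteq S$ attain $A$. This set does not depend on the $\omega_e$. With probability at least $0.98$, \eqref{e:size} holds and Lemma \ref{l:upper} holds for both $\emptyset$ and $U$. Then $Z\le9\,\OPT$, and
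\[
\opt_G(U)\le\opt_G(X)+\opt_G(X\setminus U)\le Z+3A.
\]
By Lemma \ref{l:lower}, $\OPT\le A+\opt(U)\le10A+3Z+\OPT/2$.
\end{proof}

\subsection{Lower Bound}\label{s:lower}

A spanning star can be built with $n-1$ queries and is a $2\Phi$-spanner. The next theorem therefore shows that the dependence on $c$ in Theorem \ref{t:main} must be at least linear, up to logarithmic factors.

\begin{theorem}\label{t:lower}
Let $\alpha\ge1$, $\Phi\ge30\alpha$, and let $n\ge1000$ be even. Computing a number in $[\OPT,\alpha\OPT]$ with probability $2/3$, on metrics with distances in $\{1,\Phi\}$, requires $\Omega(n\min(\Phi/\alpha,n))$ queries.
\end{theorem}
\begin{proof}
Let $k=\lfloor\min(\Phi/(30\alpha),n/1000)\rfloor$, and suppose the algorithm makes $q\le kn/100$ distinct queries. In the first input, the edges of a uniformly random perfect matching $N$ have length $1$ and all other pairs have length $\Phi$. Here $\OPT=n/2$.

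Fix the algorithm's coins. Once we specify the times of the first $k$ queries that hit $N$, the pairs queried at those times are determined. They all belong to $N$ with probability at most $(2/n)^k$. So the probability of $k$ or more hits is at most $\binom qk(2/n)^k\le(2e/100)^k<0.06$.

Obtain the second input from the first by raising each edge of $N$ to length $\Phi$ independently with probability $1/(10k)$. The two executions differ with probability at most $0.06+0.1$. The expected number of raised edges is $n/(20k)\ge50$. By a Chernoff bound, at least half that many are raised with probability $0.99$, and then $\OPT\ge\Phi n/(40k)>\alpha n/2$. So the probability of an output at most $\alpha n/2$ must differ between the two inputs by at least $1/3-0.01>0.16$, a contradiction.
\end{proof}

Two further limits apply. First, when $\Phi=4\alpha$, an $\alpha$-approximate \emph{matching} of the first input contains at least $n/4$ edges of $N$. The same counting shows that finding one takes $\Omega(n^2)$ queries. Second, a metric with distances in $\{1,2\}$ has $\OPT=n-\nu$, where $\nu$ is the maximum matching size of the graph of unit distances. For every $\delta>0$ there is an $\epsilon>0$ such that estimating $\nu$ within $\pm\epsilon n$ takes $\Omega(n^{2-\delta})$ pair queries \cite{ABRR25}. So $\alpha_0$ cannot be taken arbitrarily close to $1$.

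\subsection{Application to Normed Spaces}

We finish by supplying the spanner, using standard hashing.

\begin{corollary}\label{c:norms}
Given an even number $n$ of points in $\R^d$, the cost of their minimum-weight perfect matching can be estimated within an absolute constant factor, with probability $1-O(1/n)$. The time is $\tO(nd)$ under $\ell_1$ and $\ell_2$, and $\tO(nd^3)$ under any $\ell_p$, $1\le p\le\infty$.
\end{corollary}
\begin{proof}
Write $\|\cdot\|$ for the given norm. It is within distortion $\sqrt d$ of $\ell_2$.

\smallskip\noindent\textbf{Bounding the spread.}
Project the points onto a standard Gaussian vector, sort them, and match consecutive points. This matching is optimal for the projected points. Let $W_0$ be its true cost. With probability $1-O(1/n)$, the projection multiplies every Euclidean distance by a factor in $[n^{-3},n]$. Then $\OPT\le W_0\le n^4\sqrt d\,\OPT$. If $W_0=0$, return $0$.

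Otherwise put $\tau=W_0/(n^5\sqrt d)$. For distinct input points, even at the same location, define
\[
D(x,y)=\min\bigl(\max(\|x-y\|,\tau),\,2W_0\bigr).
\]
This is a metric, and after division by $\tau$ its distances lie in $[1,2n^5\sqrt d]$. Its optimal matching costs at most $\OPT+n\tau/2\le1.5\,\OPT<2W_0$. That matching therefore uses no pair of length $2W_0$, and so it costs at least $\OPT$.

\smallskip\noindent\textbf{Building the spanner.}
Take a map $\phi$ with $\|x-y\|\le\|\phi(x)-\phi(y)\|_1\le\gamma\|x-y\|$ for all input pairs. For $\ell_1$ this is the identity, with $\gamma=1$. A scaled Gaussian matrix with $O(\log n)$ rows works with probability $1-1/n$, with $\gamma=2$ for $\ell_2$ and $\gamma=2\sqrt d$ for $\ell_p$.

For each $r=\tau,2\tau,4\tau,\dots$ up to $4W_0$, impose $O(\log nd)$ independent randomly shifted grids of side $2\gamma r$ on the images. Add a spanning star on the points of each cell. Finally, add one star on all the points. The graph has $\tO(n)$ edges and takes $\tO(nd)$ time to build.

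Two images at $\ell_1$ distance $z$ share a cell of one grid with probability between $1-z/(2\gamma r)$ and $e^{-z/(2\gamma r)}$. So with probability $1-1/n$, for every $r$, each pair with $\|x-y\|\le r$ shares some cell, and the points in each cell have diameter $O(\gamma r\log nd)$. This gives stretch $O(\gamma\log nd)$ under $D$ for pairs with $\|x-y\|\le2W_0$. The last star gives stretch $2$ for the others. Apply Theorem \ref{t:main}, spending $O(d)$ time per distance query.
\end{proof}

\section{Conclusion}

For the cost of a minimum-weight perfect matching, the inaccuracy of near neighbor search can be moved out of the approximation ratio and into the running time. This gives a constant-factor estimate in near-linear time in every dimension. Several questions remain. The constant should be far smaller, and the factor $2$ of Goemans and Williamson is a natural target. The right exponent of $c$ in Theorem \ref{t:main} lies between $1$ and $4$. Finally, we do not know whether the theorem extends to all the constrained forest problems of \cite{GW95}.

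\end{document}
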